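\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\dv}{div}

\title{Trace forms associated to potential triples}
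\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every log canonical Calabi--Yau pair a canonical trace on the
functions with poles along the boundary. As a first main result, we prove that
a big anticanonical potential triple with an lc complement is potentially klt if
and only if the associated trace form is nondegenerate. This characterizes Fano
type varieties by periods. The main ingredient is an extension of the
Duistermaat--van der Kallen theorem from tori to all Calabi--Yau pairs: the
powers of a function have trace zero exactly when the function vanishes along an
lc place. We also show that the kernel of the trace form is a prime ideal, and
that the quotient by it is finitely generated and of klt type.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:1}

Whether a variety is of Fano type depends both on the size of its anticanonical
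systems and on their singularities. In positive characteristic, the trace of
Frobenius gives a linear test, global $F$-regularity, which controls both at
once. In this paper, we construct a trace in characteristic zero which plays the
same role.

The relevant singularities are those of a \emph{potential triple}
$(X,\Delta,D)$, a pair together with a pseudoeffective divisor. For big $D$,
Choi, Jang and Kim \cite{CJK} proved that the triple is potentially klt (pklt)
exactly when the asymptotic multiplier ideal $\mathcal J(X,\Delta,\|D\|)$ is
trivial, and exactly when the triple has a klt complement. For
$D\sim_\Q-(K_X+\Delta)$, this is a criterion for Fano type.

Let $(X,B)$ be a \emph{Calabi--Yau pair}, that is, a complex projective lc pair
with a $\Q$-divisor $B$ such that $K_X+B\sim_\Q0$. It carries a possibly
multivalued volume form $\Omega$. For a function $f$ with poles only along $B$,
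we define $\tr(f)\in\C$ as the coefficient of $\Omega$ in Deligne's
decomposition of the cohomology class of $f\Omega$
(Definition \ref{def:trace}). If $B=\Delta+D$ with $\Delta,D\ge0$, then we put
$$R_D:=H^0(X\setminus\Supp D,\OO_X),$$
and we call $(f,g)\mapsto\tr(fg)$ the \emph{trace form} on $R_D$. Our first main
result is the following.

\begin{theorem}\label{main1}
Let $(X,\Delta,D)$ be a triple with effective $\Q$-divisors $\Delta,D$. Assume
that $D$ is big and that $(X,\Delta+D)$ is a Calabi--Yau pair. Then
$(X,\Delta,D)$ is pklt if and only if the trace form on $R_D$ is nondegenerate.
\end{theorem}

Thus a $\Q$-factorial Calabi--Yau pair $(X,B)$ with big boundary has $X$ of Fano
type if and only if its trace form is nondegenerate (Corollary \ref{cor:FT}).
Theorem \ref{thm:general} is a version for big triples which are not
anticanonical.

\medskip

The proof rests on a description of the functions all of whose powers have trace
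zero.

\begin{theorem}\label{main2}
Let $(X,B)$ be a Calabi--Yau pair and $f$ a nonzero regular function on
$X\setminus\Supp B$. Then the following are equivalent:
\begin{enumerate}
\item $\tr(f^k)=0$ for all $k\ge1$.
\item $\tr(f^k)=0$ for all $k\gg0$.
\item $\ord_Ef>0$ for some lc place $E$ of $(X,B)$.
\end{enumerate}
In this case, for every regular function $g$ on $X\setminus\Supp B$, we have
$\tr(gf^k)=0$ for $k\gg0$.
\end{theorem}

For a toric pair, $\tr$ is the constant term of a Laurent polynomial, and (3)
says that the origin lies outside the Newton polytope. Theorem \ref{main2} is
then the theorem of Duistermaat and van der Kallen \cite{DK}, which is the
abelian case of Mathieu's conjecture \cite{Mat}. We assume neither a torus chart
nor a zero-dimensional lc center, and $B$ may have fractional coefficients.

\medskip

We next turn to the degenerate case. The ring $R_D$ need not be finitely
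generated, as the examples in \cite{GHK} show. However, it becomes finitely
generated modulo the kernel of the trace form.

\begin{theorem}\label{main3}
Let $(X,\Delta,D)$ be a triple with effective $\Q$-divisors $\Delta,D$ such that
$(X,\Delta+D)$ is a Calabi--Yau pair. Then
$$\pp:=\{h\in R_D\mid \tr(fh)=0\text{ for all }f\in R_D\}$$
is a prime ideal, and $R_D/\pp$ is a finitely generated normal $\C$-algebra of
klt type.
\end{theorem}

The finite generation uses the recently established existence of good minimal
models for lc pairs \cite{OAI}, \cite{HL}. The other results do not use it.

\medskip

We now discuss earlier work. Fano type varieties have been characterized through
the singularities of finitely generated Cox rings and anticanonical rings
\cite{GOST}, \cite{CG}, \cite{Zhu}. Theorem \ref{main1} has no finite generation
hypothesis. For a maximal reduced boundary, our trace is the torus period which
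appears in the mirror symmetry program of Gross, Hacking and Keel (see
\cite{HK}). Keel and Yu \cite{KY} proved the nondegeneracy of an enumeratively
defined trace on the mirror algebra of an affine log Calabi--Yau variety
containing a torus. The idea of continuing the generating series of the moments
analytically towards $0$ is taken from \cite{DK}. We replace the toric analysis
there by an estimate of log discrepancies. Theorem \ref{main3} is modeled on the
splitting prime of Aberbach and Enescu \cite{AE}.

We do not settle whether varieties of globally $F$-regular type are of Fano type
\cite{SS}, nor whether Fano type passes from a dense set of fibers to the
geometric generic fiber \cite{CLZ}, \cite{Kim}. Remark \ref{rem:p} explains what
is missing.

\medskip

Section \ref{sect:2} collects facts on triples, logarithmic forms and periods.
In Section \ref{sect:3}, we define the trace and prove Theorem \ref{main2}.
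Theorem \ref{main1} is proved in Section \ref{sect:4}, and Theorem \ref{main3}
in Section \ref{sect:5}.

\section{Preliminaries}\label{sect:2}

\subsection{Pairs and triples}

The ground field is $\C$, and $X$ is a normal projective variety of dimension
$n$. All divisors have rational coefficients. We write $A_{X,\Delta}(E)$ for the
log discrepancy of a pair along a prime divisor $E$ over $X$. An \emph{lc place}
is a prime divisor of log discrepancy $0$.

A \emph{triple} $(X,\Delta,D)$ is a pair $(X,\Delta)$ with a pseudoeffective
$\Q$-Cartier divisor $D$. It is \emph{pklt} if
$\inf_E(A_{X,\Delta}(E)-\sigma_E(D))>0$, where $\sigma_E$ is Nakayama's
asymptotic order of vanishing.

\begin{theorem}[{\cite[Theorem 1.1 and its proof]{CJK}}]\label{thm:CJK}
Let $(X,\Delta,D)$ be a triple with $D$ big. Then it is pklt if and only if
$(X,\Delta+D')$ is klt for some effective $D'\sim_\Q D$.
\end{theorem}

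\subsection{Logarithmic forms}

Let $\omega$ be a nonzero rational $N$-canonical form on a variety with function
field $K$. For a prime divisor $E$ on a normal model of $K$, put
$$A_\omega(E):=1+\tfrac1N\ord_E(\omega).$$
We extend $A_\omega$ homogeneously to multiples of $\ord_E$. We say that
$\omega$ is \emph{logarithmic} if $A_\omega\ge0$, and then we call $E$ an
\emph{lc place} of $\omega$ if $A_\omega(E)=0$. If $(X,B)$ is a Calabi--Yau pair
and $\dv(\omega)=-NB$, then $A_\omega=A_{X,B}$. We use the following standard
facts (see \cite[\S2.3 and Proposition 5.20]{KM}).

\begin{enumerate}
\item[(L1)] Let $Y$ be a smooth projective model on which $\dv(\omega)$ is
supported in a simple normal crossing (snc) divisor $\sum E_i$. Then $\omega$ is
logarithmic if and only if all $A_\omega(E_i)\ge0$. In that case, its lc places
are the monomial divisors at the strata of $\sum_{A_\omega(E_i)=0}E_i$. In
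particular, if $\dv(f)$ is supported in $\sum E_i$ and $E$ is an lc place, then
$\ord_Ef$ is a positive linear combination of some of the numbers $\ord_{E_i}f$
with $A_\omega(E_i)=0$.
\item[(L2)] If $K'/K$ is finite and $\ord_{E'}|_K=e\cdot\ord_E$, then the
pullback of $\omega$ has log discrepancy $e\,A_\omega(E)$ along $E'$.
\item[(L3)] If $\omega$ is logarithmic, then so is
$(dy/y)^{\otimes N}\wedge\omega$ on $K(y)$. More precisely, its log discrepancy
at a divisorial valuation $w$ is at least $A_\omega(w|_K)$, with equality for
Gauss extensions. Here $A_\omega$ is $0$ at the trivial valuation.
\end{enumerate}

\begin{lemma}\label{lem:poles}
Let $(X,\Delta,D)$ be a triple such that $D$ is effective and big and
$(X,\Delta+D)$ is lc. Then it is pklt if and only if there is a nonzero
$a\in R_D$ with $\ord_Ea<0$ for all lc places $E$ of $(X,\Delta+D)$.
\end{lemma}

\begin{proof}
For $D'=D+\varepsilon\dv(a)$, we have
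$$A_{X,\Delta+D'}(E)=A_{X,\Delta+D}(E)-\varepsilon\ord_Ea.$$
If the triple is pklt, then the divisor $D'$ of Theorem \ref{thm:CJK} has this
form with $\varepsilon>0$. We have $a\in R_D$ because $D'\ge0$, and $a$ has a
pole along every lc place. Conversely, let $a$ be given. For small rational
$\varepsilon>0$, the divisor $D'$ is effective, and the displayed number is
positive for all prime divisors on a log resolution of $\Delta+D$ and $\dv(a)$.
Hence $(X,\Delta+D')$ is klt.
\end{proof}

\subsection{Periods}

Let $V$ be a smooth quasi-projective variety of dimension $n$, and $\overline V$
a compactification with snc boundary. We recall the following from \cite{Del2}
and \cite[Chapters 3 and 4]{PS}.

\begin{enumerate}
\item[(H1)] The regular $n$-forms on $V$ with logarithmic poles on $\overline V$
inject into $H^n(V,\C)$ with image $F^nH^n(V,\C)$, and $F^{n+1}=0$.
\item[(H2)] Let $E$ be a boundary component and $E^\circ$ the complement in $E$
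of the other components. The residue
$\Res_E\colon H^n(V)\to H^{n-1}(E^\circ)(-1)$ is a morphism of mixed Hodge
structures. It vanishes on the image of $H^n(V\cup E^\circ)$.
\item[(H3)] Every mixed Hodge structure has Deligne's decomposition
$H_\C=\bigoplus I^{p,q}$, with $F^m=\bigoplus_{p\ge m}I^{p,q}$. It is preserved
by all morphisms of mixed Hodge structures.
\end{enumerate}

We denote by $\pr$ the projection onto $\bigoplus_qI^{n,q}$. The next lemma is a
form of the classical estimate for degenerating periods.

\begin{lemma}\label{lem:growth}
Let $t\colon\mathcal V\to\C^*$ be a smooth quasi-projective morphism of relative
dimension $n$ with irreducible general fiber. Let $\Theta$ be a regular
logarithmic $(n+1)$-form on $\mathcal V$. Suppose that, for some rational
$\varepsilon>0$, we have $A_\Theta(w)\ge\varepsilon\,w(t)$ for all divisorial
valuations $w$ with $w(t)>0$. Let $\gamma_t\in H_n(\mathcal V_t,\C)$ be a flat
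family on a small sector at $0$. Then there is an $m$ such that
$$\int_{\gamma_t}\frac{\Theta}{dt}
=O\big(|t|^{\varepsilon-1}\,\big|\log|t|\big|^m\big)\qquad(t\to0).$$
\end{lemma}

\begin{proof}
Choose an snc compactification of the generic fiber. After a base change $t=s^M$
with $M\varepsilon\in\Z$, semistable reduction \cite[Theorem 7.17]{KM} extends it
to a smooth projective model over a neighborhood of $s=0$. The central fiber is
reduced, and its union with the horizontal boundary is snc. By (L2) and the
hypothesis, $s^{-M\varepsilon}\Theta$ has at most simple poles along this union.
Thus
$$s^{-M\varepsilon}\Theta=\frac{ds}{s}\wedge\eta$$
for a relative logarithmic $n$-form $\eta$. The relative logarithmic de Rham
complex computes the canonical extension of the Gauss--Manin connection, whose
residue is nilpotent \cite[\S5]{SZ}. The form $\eta$ defines a holomorphic
section of this extension. Hence its periods are polynomials in $\log s$ with
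holomorphic coefficients \cite[II.5]{Del1}. Finally,
$\Theta/dt=M^{-1}t^{\varepsilon-1}\eta$.
\end{proof}

\section{The trace and vanishing of moments}\label{sect:3}

Let $(X,B)$ be a Calabi--Yau pair. Choose an $N$-canonical form $\omega$ with
$\dv(\omega)=-NB$ and $N$ minimal. The $N$-th roots of $\omega$ form a connected
\'etale $\mu_N$-cover
$$V\to X_{\rm reg}\setminus\Supp B.$$
It carries a nowhere vanishing $n$-form $\Omega$ with
$\Omega^{\otimes N}=\omega$, which is logarithmic by (L2). Let $\chi$ be the
character by which $\mu_N$ acts on $\Omega$.

\begin{lemma}\label{lem:line}
The $\chi$-eigenspace of $F^nH^n(V,\C)$ is the line spanned by $[\Omega]$.
\end{lemma}

\begin{proof}
By (H1), we have $[\Omega]\ne0$. Moreover, a nonzero element of the eigenspace
is a logarithmic form $g\Omega$, with $g$ regular on
$X_{\rm reg}\setminus\Supp B$. Let $E$ be a component of $B$ with coefficient
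$b>0$. Then (L2) gives $1-b+\ord_Eg\ge0$, so the integer $\ord_Eg$ is
nonnegative. Thus $g$ is regular on $X$, hence constant.
\end{proof}

By (H3), the projection $\pr$ commutes with $\mu_N$. We can therefore make the
following definition.

\begin{definition}\label{def:trace}
For $f\in H^0(X\setminus\Supp B,\OO_X)$, the \emph{trace} $\tr(f)\in\C$ is given
by
$$\pr[f\Omega]=\tr(f)\,[\Omega].$$
\end{definition}

The trace is linear and $\tr(1)=1$. It depends only on $(X,B)$, since $\omega$
is unique up to a constant.

\begin{proposition}\label{prop:easy}
If $\ord_Ef>0$ for some lc place $E$ of $(X,B)$, then $\tr(f)=0$.
\end{proposition}

\begin{proof}
Choose an snc compactification of $V$ with a boundary component $E'$ lying over
$E$. By (L2), the form $\Omega$ has a simple pole along $E'$. Its residue is a
nonzero logarithmic top form on $E'^\circ$, so $\Res_{E'}[\Omega]\neq0$ by (H1).
The form $f\Omega$ is regular on $V\cup E'^\circ$, so $\Res_{E'}[f\Omega]=0$. By
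(H2) and (H3),
$$\tr(f)\Res_{E'}[\Omega]=\Res_{E'}\pr[f\Omega]=\pr\Res_{E'}[f\Omega]=0.\qedhere$$
\end{proof}

The converse direction holds for any logarithmic form and any cycle with a
nonzero period.

\begin{proposition}\label{prop:moments}
Let $\Omega$ be a regular logarithmic $n$-form on a smooth quasi-projective
variety $V$ of dimension $n$. Let $\gamma\in H_n(V,\C)$ satisfy
$\int_\gamma\Omega\ne0$, and let $f$ be a nonzero regular function on $V$. If
$\ord_Ef\le0$ for all lc places $E$ of $\Omega$, then
$\int_\gamma f^k\Omega\neq0$ for infinitely many $k$.
\end{proposition}

\begin{proof}
Take a smooth projective model on which $\dv(\Omega)$ and $\dv(f)$ are supported
in an snc divisor $\sum E_i$. By hypothesis, there is an integer $M\ge1$ with
$A_\Omega(E_i)\ge\frac1M\ord_{E_i}f$ for all $i$. By (L1), the $M$-canonical
form $\Omega^{\otimes M}/f$ is logarithmic. Put
$$\mathcal V:=\{(x,t)\in V\times\C^*\mid t\ne f(x)\},\qquad u:=t-f,$$
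and consider the regular form
$$\Theta:=\frac{dt\wedge\Omega}{t-f}=\frac{du}{u}\wedge\Omega
=\frac tu\cdot\frac{dt}{t}\wedge\Omega$$
on $\mathcal V$. The function field of $\mathcal V$ is $\C(V)(u)=\C(V)(t)$. We
apply (L3) with $y=u$ to $\Omega$ and to $\Omega^{\otimes M}/f$, and with $y=t$
to $\Omega$. For every divisorial valuation $w$, this gives
$$A_\Theta(w)\ge0,\qquad A_\Theta(w)\ge\tfrac1Mw(f),\qquad
A_\Theta(w)\ge w(t)-w(u).$$
Suppose that $w(t)>0$. If $w(u)\le\frac12w(t)$, then the third inequality gives
$A_\Theta(w)\ge\frac12w(t)$. Otherwise
$w(f)\ge\min\{w(t),w(u)\}\ge\frac12w(t)$, and the second gives
$A_\Theta(w)\ge\frac1{2M}w(t)$. Hence Lemma \ref{lem:growth} applies with
$\varepsilon=\frac1{2M}$.

Represent $\gamma$ by a compact cycle. For $|t|\gg0$, this cycle lies in
$\mathcal V_t$, and
$$\Phi(t):=\int_\gamma\frac{\Omega}{t-f}
=\sum_{k\ge0}t^{-k-1}\int_\gamma f^k\Omega .$$
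Suppose that only finitely many terms are nonzero. Then $\Phi$ is a nonzero
polynomial in $1/t$ without constant term. Thus $|\Phi(t)|\ge c/|t|$ near $0$
for some $c>0$.

Outside a finite subset of $\C^*$, the map $\mathcal V\to\C^*$ is a topological
fibration \cite{Ver}. Transport $\gamma$ to a sector at $0$ along a path avoiding
this subset. Periods over flat families are holomorphic, so the resulting family
$\gamma_t$ satisfies $\Phi(t)=\int_{\gamma_t}\Theta/dt$ by analytic
continuation. Lemma \ref{lem:growth} now gives $\Phi(t)=o(1/|t|)$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Proposition \ref{prop:easy} gives $(3)\Rightarrow(1)$. It also gives the last
assertion, since $\ord_E(gf^k)>0$ for $k\gg0$. The implication
$(1)\Rightarrow(2)$ is trivial.

Assume (2). The composition of $\pr$ with the projection to the
$\chi$-eigenspace is a linear map $H^n(V,\C)\to\C[\Omega]$. Hence there is
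$\gamma\in H_n(V,\C)$ with $\tr(g)=\int_\gamma g\Omega$ for all
$g\in H^0(X\setminus\Supp B,\OO_X)$. In particular $\int_\gamma\Omega=1$. By
Proposition \ref{prop:moments}, the function $f$ vanishes along an lc place of
$\Omega$. By (L2), this place restricts to a multiple of an lc place of $(X,B)$.
\end{proof}

\begin{example}
(1) Let $B\subset\mathbb P^3$ be a smooth quartic. Its only lc place is $B$, and
no nonzero regular function on $\mathbb P^3\setminus B$ vanishes along $B$. Hence
for every such function $f$, the Griffiths residue of $f^k\Omega$ has nonzero
$(2,0)$-part for infinitely many $k$.

(2) Let $X$ be the projective cone over a smooth plane cubic and $B$ the curve at
infinity. The blow-up of the vertex is an lc place. By
Proposition \ref{prop:easy}, the trace is the evaluation at the vertex.
\end{example}

\section{The trace form of a triple}\label{sect:4}

Let $(X,\Delta,D)$ be as in Theorem \ref{main3}, and write $B=\Delta+D$ and
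$R=R_D$. Below, $A,A',A_0$ denote finitely generated $\C$-subalgebras of $R$. Put
$$\pp_A:=\{h\in A\mid\tr(ah)=0\text{ for all }a\in A\}.$$
This is an ideal of $A$. We call an lc place $E$ \emph{$A$-finite} if
$\ord_E\ge0$ on $A$. It then defines a prime ideal
$\qq_E:=\{h\in A\mid\ord_Eh>0\}$.

Let $f_1,\dots,f_r$ generate $A$. A \emph{resolution for $A$} is a log resolution
$\pi\colon Y\to X$ of $(X,B)$ on which $(1:f_1:\dots:f_r)$ is a morphism. Let $P$
be the pullback of the hyperplane at infinity. It is supported in
$\pi^{-1}(\Supp D)$. A general linear combination $a$ of $1,f_1,\dots,f_r$ has
$\dv(a)=H-P$, where $H$ is a general member of a free linear system.

By (L1), the center of an lc place $E$ on $Y$ is a stratum. The place is
$A$-finite exactly when this stratum is not contained in $\Supp P$, and then
$\qq_E$ is the ideal of its image in $\Spec A$. Consequently:
\begin{itemize}
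\item only finitely many ideals $\qq_E\subset A$ occur;
\item $\ord_Ea=0$ if $E$ is $A$-finite, and $\ord_Ea<0$ otherwise.
\end{itemize}

\begin{proposition}\label{prop:prime}
The ideal $\pp_A$ is the largest among the ideals $(0)$ and $\qq_E$, where $E$
runs over the $A$-finite lc places. Moreover, $\pp_{A'}\cap A=\pp\cap A$ for all
sufficiently large $A'\supset A$. In particular, $\pp$ is prime.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:easy}, we have $\qq_E\subset\pp_A$. Let $h\in A$ be
nonzero and in no $\qq_E$. Take a resolution for $A$ which also resolves
$\dv(h)$, and take $a$ as above. Let $E_i$ be an lc place which is a divisor on
this resolution. If $E_i$ is $A$-finite, then $\ord_{E_i}h=\ord_{E_i}a=0$.
Otherwise $\ord_{E_i}a<0$. Thus $\ord_{E_i}(ha^m)\le0$ for all $i$ when $m\gg0$.
By (L1), the same inequality holds at every lc place. Theorem \ref{main2} gives
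$\tr((ha^m)^k)\neq0$ for some $k\ge1$, so $h\notin\pp_A$.

Therefore the ideal $\pp_A$ is the union of the finitely many primes $(0)$ and
$\qq_E$. By prime avoidance, it is one of them.

The prime ideals $\pp_{A'}\cap A$ decrease as $A'$ grows, and their intersection
is $\pp\cap A$. Since $A$ has finite dimension, they are eventually constant.
Hence $\pp\cap A$ is prime for every $A$, and so $\pp$ is prime.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that the triple is pklt, and take $a$ as in Lemma \ref{lem:poles}. If
$a\in A$, then no lc place is $A$-finite. Thus $\pp\cap A\subset\pp_A=0$ by
Proposition \ref{prop:prime}. Hence $\pp=0$.

Conversely, suppose that $\pp=0$. Since $D$ is big, some $A_0$ has fraction field
$\C(X)$. By Proposition \ref{prop:prime}, there is $A\supset A_0$ with
$\pp_A\cap A_0=0$. An $A$-finite lc place $E$ would satisfy $\qq_E\cap A_0=0$.
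Then $\ord_E$ would be trivial on $\C(X)$, which is absurd. So no lc place is
$A$-finite, and a general $a\in A$ as above has a pole along every lc place. The
triple is pklt by Lemma \ref{lem:poles}.
\end{proof}

\begin{corollary}\label{cor:FT}
A $\Q$-factorial normal projective variety $X$ is of Fano type if and only if
there is a Calabi--Yau pair $(X,B)$ with $B$ big whose trace form on $R_B$ is
nondegenerate. In this case, every Calabi--Yau pair $(X,B)$ has a nondegenerate
trace form.
\end{corollary}

\begin{proof}
The variety $X$ is of Fano type if and only if $-K_X$ is big and $(X,D')$ is klt
for some effective $D'\sim_\Q-K_X$. Now apply Theorems \ref{thm:CJK} and
\ref{main1} to the triple $(X,0,B)$.
\end{proof}

For a triple which is not anticanonical, there is a criterion which uses all
periods in place of the trace. Suppose only that $D\ge0$ and that $(X,\Delta+D)$
is lc. Choose $N\ge2$ and general very ample divisors $H_1,H_2$ with
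$N(K_X+\Delta+D)\sim H_1-H_2$. Let $\omega$ be an $N$-canonical form with divisor
$H_1-H_2-N(\Delta+D)$. It is logarithmic and has the same lc places as
$(X,\Delta+D)$. Let $V$ be a connected component of the variety of $N$-th roots
of $\omega$ over $X_{\rm reg}\setminus\Supp(\Delta+D+H_1+H_2)$, and let $\Omega$
be the tautological form on $V$.

\begin{theorem}\label{thm:general}
Assume in addition that $D$ is big. Then $(X,\Delta,D)$ is pklt if and only if,
for every $\gamma\in H_n(V,\C)$ with $\int_\gamma\Omega\ne0$, the form
$(f,g)\mapsto\int_\gamma fg\,\Omega$ on $R_D$ is nondegenerate.
\end{theorem}

\begin{proof}
Suppose that the triple is pklt. Take $a$ as in Lemma \ref{lem:poles}, and let
$h\in R_D$ be nonzero. By (L1), the function $ha^m$ vanishes along no lc place
when $m\gg0$. By (L2) and Proposition \ref{prop:moments}, we have
$\int_\gamma(ha^m)^k\Omega\ne0$ for some $k\ge1$. So $h$ is not in the kernel.

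Suppose that the triple is not pklt. The two observations before
Proposition \ref{prop:prime} do not use the Calabi--Yau condition. By the second
and Lemma \ref{lem:poles}, every $A$ has an $A$-finite lc place. Fix $A_0$ with
fraction field $\C(X)$. The finitely many ideals $\qq_E\subset A_0$ are nonzero,
so they contain a common nonzero element $h$.

Fix an snc compactification $\overline V$. The algebras $A$ form a directed set,
and $\overline V$ has finitely many strata. Hence there is a stratum $Z$ such
that, for every $A\supset A_0$, some lc place $E_A$ of $\Omega$ with center $Z$
is nonnegative on $A$. The iterated residue of $\Omega$ is a nonzero logarithmic
top form on the open stratum $Z^\circ$. By (H1), it has a nonzero period on a
cycle $\sigma$ in $Z^\circ$. Let $\gamma$ be the iterated tube over $\sigma$.
Then $\int_\gamma\Omega\ne0$.

On the toroidal blow-up extracting $E_A$, the open part $E_A^\circ$ is a torus
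bundle over $Z^\circ$. Therefore $\gamma$ is homologous in $V$ to a circle tube
over a cycle in $E_A^\circ$, and it bounds in $V\cup E_A^\circ$. For $f\in A$,
the form $fh\Omega$ is regular on $V\cup E_A^\circ$. Thus
$\int_\gamma fh\Omega=0$ for all $f\in R_D$.
\end{proof}

\begin{remark}\label{rem:p}
Suppose that $K_X+B\sim0$ and that $n$ components of $B$ cross normally at a
smooth point. By (H2) and (H3), $\tr(f)$ is the iterated residue of $f\Omega$ at
this point, when $\Omega$ is normalized to have residue $1$. This formula makes
sense modulo $p$. For $q=p^e$ and $f\in H^0(X_p,(q-1)B_p)$, the map
$F^e_*\OO_{X_p}\to\OO_{X_p}$ defined by $f\Omega^{1-q}$ sends $1$ to
$\tr(f)^{1/q}$. Thus nondegeneracy of the trace form is the counterpart of global
$F$-regularity. However, $X_p\setminus B_p$ can carry functions which do not lift
to characteristic zero, and we have no control of their traces. For this reason,
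Theorem \ref{main1} does not answer the question of \cite{SS}. The same
difficulty arises for special fibers of a family.
\end{remark}

\section{Finite generation}\label{sect:5}

We return to the setting of Theorem \ref{main3}, with $\dv(\omega)=-NB$. In this
section, the trivial valuation also counts as an lc place. Its center is the
whole variety and its ideal is $(0)$. We use the following results.

\begin{enumerate}
\item[(M1)] Let $(Y,\Gamma)$ be a projective $\Q$-factorial dlt pair with
$K_Y+\Gamma$ pseudoeffective. Then some $(K_Y+\Gamma)$-MMP ends with a model on
which the log canonical divisor is semiample \cite{OAI}, \cite{HL}.
\item[(M2)] Let $(Y,\Gamma)\to T$ be a projective contraction from a dlt pair
with $K_Y+\Gamma\sim_\Q0$. Then a minimal element among the images of $Y$ and of
its lc centers is normal \cite[Chapter 6]{Fuj}.
\item[(M3)] In the situation of (M2), the canonical bundle formula gives a
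generalized pair on $T$. Its log discrepancy along a divisor $Q$ over $T$ is
$$\inf\{A_{Y,\Gamma}(E)/m\mid \ord_E|_{\C(T)}=m\cdot\ord_Q,\ m>0\}.$$
It is generalized klt if all lc centers dominate $T$ \cite{FG}.
\end{enumerate}

We first enlarge any $A$ to an algebra to which (M2) applies.

\begin{lemma}\label{lem:model}
Every $A$ is contained in a finitely generated subalgebra $A^\sharp\subset R$ for
which there is a projective contraction $Y^\circ\to\Spec A^\sharp$ with the
following properties: $Y^\circ$ is birational to $X$, the divisor
$B^\circ:=-\frac1N\dv(\omega)$ on $Y^\circ$ is effective, and
$(Y^\circ,B^\circ)$ is dlt.
\end{lemma}

\begin{proof}
Take a resolution $\pi\colon Y\to X$ for $A$, with $H\sim P$ as in
Section \ref{sect:4}. Write $-\frac1N\dv(\omega)=B^+-B^-$ on $Y$, where
$B^\pm\ge0$ have no common component. Let $G$ be the sum of the components of
$\pi^{-1}(\Supp D)\cup\Exc(\pi)$ which are not lc places. For small rational
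$\delta>0$, put
$$\Gamma:=B^++\delta G+\delta H,\qquad L:=B^-+\delta G+\delta P.$$
Then $(Y,\Gamma)$ is dlt and $K_Y+\Gamma\sim_\Q L\ge0$. Put
$A^\sharp:=H^0(Y\setminus\Supp L,\OO_Y)$. This ring contains $A$. It lies in $R$
because $\pi_*L$ is supported in $\Supp D$.

By (M1), there is a minimal model $(Y',\Gamma')$ with a contraction
$\varphi\colon Y'\to T$. The transform of $L$ is $L'=\varphi^*L_T$ for an
effective ample divisor $L_T$. The MMP preserves the sections of multiples of
$L$, so $T\setminus\Supp L_T=\Spec A^\sharp$. On $Y^\circ:=Y'\setminus\Supp L'$,
the divisor $B^\circ$ is the transform of $B^+$. Hence $0\le B^\circ\le\Gamma'$
there.
\end{proof}

We call an algebra with the properties of $A^\sharp$ \emph{good}. For any $A$, we
put $W_A:=\Spec A/\pp_A$.

\begin{proof}[Proof of Theorem \ref{main3}]
The ideal $\pp$ is prime by Proposition \ref{prop:prime}.

\smallskip\noindent
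\textbf{Step 1.} We show that $\pp_A=\pp\cap A$ for all large $A$.

Choose $A_0$ whose image in $R/\pp$ has the maximal transcendence degree $d$. For
large $A$, we have $\pp_A\cap A_0=\pp\cap A_0$. Hence
$$\dim A/\pp_A\ge d=\dim A/(\pp\cap A).$$
Since $\pp\cap A\subset\pp_A$ are prime ideals, they are equal. Thus $R/\pp$ is
the directed union of the rings $\OO(W_A)$ for large $A$, and all these $W_A$
have dimension $d$.

\smallskip\noindent
\textbf{Step 2.} We show that for large $A$ there is a nonempty open set
$W^\circ\subset W_A$ with $R/\pp\subset\OO(W^\circ)$.

Fix a large $A$ and a resolution $Y$ for it. For $A'\supset A$, choose an
$A'$-finite lc place $E$ with $\qq_E=\pp_{A'}$. Its center $Z$ on $Y$ is a
stratum, and the open stratum $Z^\circ$ dominates $W_A$. The open part $E^\circ$
of $E$ is a torus bundle over $Z^\circ$, and the elements of $A'$ restrict to
regular functions on $E^\circ$. These functions are algebraic over $\C(W_A)$, so
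they are constant on the fibers of the torus bundle. Hence
$$\OO(W_{A'})\subset\OO(Z^\circ).$$
There are finitely many strata $Z$, so the degrees $[\C(W_{A'}):\C(W_A)]$ are
bounded. Enlarging $A$ and changing $Y$ accordingly, we may assume that they are
all $1$. Choose $W^\circ$ such that each of the finitely many maps
$Z^\circ\to W_A$ is flat and surjective over $W^\circ$. A rational function on
$W_A$ whose pullback to $Z^\circ$ is regular is then regular on $W^\circ$.

\smallskip\noindent
\textbf{Step 3.} We show that the union in Step 1 stabilizes.

Fix a large good $A$ with model $(Y^\circ,B^\circ)$, and put $W=W_A$. An lc place
is $A$-finite exactly when it has a center on $Y^\circ$. By
Proposition \ref{prop:prime}, $W$ is therefore the smallest of the images of
$Y^\circ$ and its lc centers. It is normal by (M2).

Let $A'\supset A$ be good, with model $(Y'^\circ,B'^\circ)$, and put $W'=W_{A'}$.
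Then $W'$ is normal and $W'\to W$ is birational. Choose an lc place $E$ with
$\qq_E=\pp_{A'}$. Let $S\subset Y^\circ$ and $S'\subset Y'^\circ$ be its centers.
Adjunction gives dlt pairs on $S$ and $S'$ with effective boundaries and
$\Q$-trivial log canonical divisors. They are projective and surjective over $W$
and $W'$, respectively.

The field $\C(E)$ is purely transcendental over both $\C(S)$ and $\C(S')$. Hence
the Stein factorizations $\widetilde W\to W$ and $\widetilde W'\to W'$ have the
same function field, and $\widetilde W'\to\widetilde W$ is a birational morphism.
Up to a constant, the residue of $\omega$ along $E$ is the product of its residue
on $S$ with forms $(dy/y)^{\otimes N}$. The same holds for $S'$. By (L3), the
generalized pairs given by (M3) on $\widetilde W$ and $\widetilde W'$ therefore
have the same log discrepancies.

Every lc center of $S$ dominates $W$, by the minimality of $W$. So the
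generalized pair on $\widetilde W$ is generalized klt. In particular, only
finitely many exceptional divisors over $\widetilde W$ have log discrepancy at
most $1$. (Apply \cite[Proposition 2.36]{KM} on a resolution to which the moduli
part descends.) Every prime divisor of $\widetilde W'$ has log discrepancy at
most $1$, because the boundary of $S'$ is effective. By Step 2, the morphism
$\widetilde W'\to\widetilde W$ is an isomorphism over $W^\circ$.

Thus, for a given $S$, the set of prime divisors of $\widetilde W'$ is determined
by a subset of a fixed finite set. That set consists of the exceptional divisors
just mentioned and the divisors of $\widetilde W$ lying over
$W\setminus W^\circ$. A normal affine variety is determined by its prime
divisors, and $\OO(W')=\OO(\widetilde W')\cap\C(W)$. Since there are finitely
many choices of $S$, only finitely many rings $\OO(W')$ occur. Good algebras are
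cofinal by Lemma \ref{lem:model}. Hence $R/\pp=\OO(W)$ once $A$ is large enough,
and this ring is finitely generated and normal.

Finally, the affine variety $\widetilde W$ supports a generalized klt pair, so it
is of klt type. The normal ring $\OO(W)$ is a direct summand of its finite
extension $\OO(\widetilde W)$. Hence it is of klt type by
\cite[Theorem 1.1]{Zh}.
\end{proof}

\end{document}
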